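# Working Sets, Asymmetry, and Linear-Time Shortest Paths on Pointer Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** The single-source shortest path problem asks for the distance from one vertex to all others. Dijkstra's algorithm also sorts these distances, and a working-set heap lets it sort them about as fast as the graph allows. We ask what the distances cost when no sorting is required. We give a deterministic pointer machine algorithm that only adds and compares weights. It runs in $O(m+n\log\log n+n\log\kappa)$ time on any directed graph with positive real weights, where the *asymmetry* $\kappa$ is the largest factor by which the way back along an arc is longer than the arc. The bound does not depend on the ratio between the weights, and $\kappa$ need not be known. Undirected graphs have $\kappa=1$, so for them the algorithm takes linear time whenever $m\ge n\log\log n$. Fibonacci heaps need $m\ge n\log n$. The algorithm scans vertices in batches, and a working-set argument shows that scheduling the batches is cheap.

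## 1 Introduction

The single-source shortest path problem (SSSP) is the standard application of heaps. On a graph with $n$ vertices and $m$ arcs, Dijkstra's algorithm [4] with a Fibonacci heap [11] takes $O(m+n\log n)$ time. It runs on a pointer machine and only adds and compares weights. The second term pays for a by-product: the vertices leave the heap sorted by distance.

**Adaptive bounds.** In a working-set heap, recently pushed elements are cheap to pop [17, 18]. Haeupler, Hladík, Rozhoň, Tarjan and Tětek [14] show that such a heap makes Dijkstra's algorithm universally optimal for *ordering* the vertices by distance. Van der Hoog, Iacono, Rotenberg and Rutschmann [16] bring this result to pointer machines, up to an inverse-Ackermann overhead per arc. No heap can do much better, since ordering the leaves of a star takes $\Omega(n\log n)$ comparisons. For the distances alone, that obstacle disappears.

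**RAM model.** For undirected graphs with integer weights, Thorup [22] computes distances in linear time on a word RAM. His algorithm reads the scale of a weight from its bits. With comparisons alone, finding all scales can be as hard as sorting.

**Distances without sorting.** Let $r$ be the ratio of the largest to the smallest weight. Pettie and Ramachandran [21] solve undirected SSSP on a pointer machine in $O(m\alpha(m,n)+\min\{n\log n,\,n\log\log r\})$ time. They show that hierarchy-based algorithms cannot avoid the last term.

For arbitrary weights, Duan, Mao, Shu and Yin [6] give a randomized $O(m\sqrt{\log n\log\log n})$ bound for undirected graphs. It was derandomized by Yan [23] and improved by Kadria and Roditty [19]. Most recently, Gholami and Hajiaghayi [12] gave a Las Vegas algorithm with near-linear expected time, which uses word operations. For directed graphs, the sorting bound was first beaten in [7]. The current bounds are $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$ [8] and, for $m=O(n)$, $O(n\sqrt{\log n}\,(\log\log n)^{1/4})$ [13].

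**Our results.** Let the *asymmetry* of a graph be the least $\kappa\ge1$ such that $\operatorname{dist}(v,u)\le\kappa\,w(u,v)$ for every arc $(u,v)$ that lies on a cycle. We solve SSSP in $O(m+n\log\log n+n\log\kappa)$ time, deterministically and on a pointer machine.

- For undirected graphs with $m\ge n\log\log n$, the running time is linear. To our knowledge, no linear bound for arbitrary real weights was known at any density $m=o(n\log n)$.
- The same holds for directed graphs of polylogarithmic asymmetry. For $m=O(n)$, we improve on [8, 13] whenever $\kappa\le2^{O(\sqrt{\log n})}$.

Several ingredients are known. Settling a whole range of distances at once goes back to Dial [3] and Dinitz [5]. A minimum spanning tree guides the search in [22, 21], and [6] keeps only a few selected vertices in the heap. Contracting edges far below the current scale is common in approximation algorithms [20]. We partition a tree as in [10], and Lemma 10 adapts the usual count of nodes in a net-tree [15].

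We do not reach linear time for $m=O(n)$, and we claim no improvement over [12] for such undirected graphs. Whether the term $n\log\log n$ can be removed remains open.

## 2 Preliminaries

**The model.** We use the pointer machine of [16], with one more instruction that adds two data nodes. Data nodes hold nonnegative reals or $\infty$. Multiplying by $2^k$ takes $k$ additions. Counters and identifiers are stored as multiples of one fixed weight. We double all weights at the start, so that half of each weight is available. The original distances are recovered by summing along the shortest path tree. An undirected edge is a pair of opposite arcs, and logarithms are binary.

**Labels.** Each vertex has a label $D(v)$. To *scan* $u$ is to set $D(v)\gets\min\{D(v),D(u)+w(u,v)\}$ for each arc $(u,v)$. Given initial labels $D_0$, let $d(v)=\min_u(D_0(u)+\operatorname{dist}(u,v))$. Always $D(v)\ge d(v)$. We call $v$ *correct* if $D(v)=d(v)$, and a correct vertex stays correct.

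A path is *tight* if $d(v)=d(u)+w(u,v)<\infty$ on each of its arcs. Tight paths are shortest paths. Every vertex with finite $d(v)$ ends a tight path whose first vertex is initially correct.

**Working-set heaps.** A Fibonacci heap supports `Push`, `Peek` and `DecreaseKey` in amortized constant time. It supports `Pop` and deletion in amortized logarithmic time [11]. The *age* of an element is the number of pushes since its own, inclusive. We need only the coarsest form of the bucketing by age that underlies [18, 14, 16].

**Lemma 1.** For any $A\ge2$, a pointer machine can maintain a heap of $O(n)$ elements with the following amortized costs: $O(1)$ for `Peek` and `DecreaseKey`, and $O(\log A)$ for `Push`. Removing an element costs $O(\log A)$ if its age is at most $A$, and $O(\log n)$ otherwise.

*Proof.* Keep the elements of age at most $A$ in one Fibonacci heap and the others in a second. A queue of the last $A$ pushes identifies the element, if any, that must move to the second heap. Each element records which heap holds it. ∎

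**Theorem 2.** SSSP on a directed graph with positive real weights and asymmetry $\kappa$ can be solved deterministically on a pointer machine in time
$$O\big(m+n\log\log n+n\log\min\{\kappa,n\}\big),$$
using only additions and comparisons of weights. The algorithm is not given $\kappa$.

**Corollary 3.** On every connected undirected graph with $m\ge n\log\log n$, the algorithm takes $O(m)$ time. It is thus universally optimal for computing distances: no algorithm tailored to the graph has a smaller worst case over all weightings, up to a constant factor.

*Proof.* Use distinct powers of two as weights, so that all distances differ. Lowering any one weight far enough then changes a distance. Hence a correct algorithm must read every weight. ∎

## 3 A shortest path algorithm

Dijkstra's algorithm can be viewed as a clock that runs through the distances. If every arc entering a set of vertices weighs at least $\pi$, the set needs attention only once per $\pi$ units of time. Two difficulties remain.

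1. Sets at many different scales compete for one clock, so the event queue may be large. We show that almost every event is young when it is popped.
2. We cannot afford to learn the scale of every vertex, as a star shows. We learn it only near arcs that connect distant parts of the graph. The remaining vertices are handled once slightly before the clock reaches them and once slightly after.

In Sections 3 and 4 the graph is strongly connected, $n$ exceeds a suitable constant, and we are given a power of two $\kappa<n$. Let $K$ be the least power of two that is at least $\log^3n$, and let $Q=4\kappa K$. Note that $\log Q=O(\log n)$. We prove the following.

**Proposition 4.** Given any initial labels, there is an algorithm that runs in $O(m+n\log Q)$ time and changes labels only by scanning. If the asymmetry is at most $\kappa$, then all vertices are correct at the end.

Statements about distances and shortest paths below assume that the asymmetry is at most $\kappa$. The time bounds and counts do not.

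### 3.1 Our pointer machine implementation

We use the following theorem as a black box and prove it in Section 4.

**Theorem 5 (Decomposition).** In $O(m+n\log Q)$ time we can delete some arcs that lie on no shortest path, mark every other arc as *local* or *transit*, and compute the following.

- **(D1) Clusters.** The vertices are partitioned into clusters of size at most $K$. Each cluster $C$ has a number $\beta(C)\ge0$, and every arc entering or leaving $C$ weighs at least $\beta(C)$. Transit arcs join different clusters.

- **(D2) Windows.** Each window $W$ is a union of clusters and has a scale $\sigma(W)$ that is at most $\beta(C)$ for each of them. Each vertex lies in at most two windows. We have $\operatorname{dist}(u,v)\le Q^3\sigma(W)$ for all $u,v\in W$. The windows form a directed acyclic graph, given in topological order.

- **(D3) Routes.** Every shortest path of local arcs splits into consecutive vertex-disjoint subpaths $P_1,\dots,P_q$. The arcs between these subpaths join different clusters. There are windows $W_i\supseteq P_i$ and an index $p$ such that
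$$W_1\to\dots\to W_p\gets\dots\gets W_q.$$

- **(D4) Stations.** There is a rooted forest of $O(n/\log n)$ stations. Each station $S$ has a number $\eta(S)>0$, stored along with its half. A parent's number is at least twice that of its child. Some windows are assigned to a station $S(W)$, and each of these is marked *quiet* or *timed*.
  - (a) If $W$ contains an end of a transit arc $f$, then $W$ is assigned and $\eta(S(W))\le w(f)$.
  - (b) If $W\to W'$ and $W$ is assigned, then so is $W'$, and $S(W)$ equals $S(W')$ or is an ancestor of it.
  - (c) If $u$ and $v$ lie in quiet windows of $S$ or of its descendants, then $\operatorname{dist}(u,v)\le\eta(S)/8$.

- **(D5) Cells.** There are $O(n/\log n)$ disjoint cells that cover all timed windows. Each cell $B$ is a union of clusters and has at most $2K$ vertices. It points to a period $\pi>0$ such that $2\pi\le\beta(C)$ for each of its clusters, and $\operatorname{dist}(u,v)\le5Q\pi$ for all $u,v\in B$. Distinct periods differ by a factor of at least two.

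We first define two subroutines. Let $X$ be a Fibonacci heap of vertices keyed by their labels. The call `Advance`$(X,\tau)$ pops and scans the minimum of $X$ for as long as its label is below $\tau$. Popped vertices are not pushed back.

**Lemma 6.** Let the vertices of a tight path $z_1,\dots,z_r$ be pushed onto $X$ together. Suppose $z_1$ is correct at the start of every later call `Advance`$(X,\tau)$ with $\tau>d(z_1)$. Then the $z_j$ are popped in order, and each is correct when popped. Moreover, $z_j$ has been popped once a call with $\tau>d(z_j)$ ends.

*Proof.* Calls with $\tau\le d(z_1)$ pop no $z_j$. In the other calls, the first unpopped vertex $z_i$ is correct, by assumption or because $z_{i-1}$ was correct when scanned. For $j>i$ we have $D(z_j)\ge d(z_j)>D(z_i)$, so $z_j$ cannot be popped before $z_i$. A call with $\tau>d(z_i)$ cannot end before popping $z_i$. ∎

The second subroutine is `Cover`$(W)$. If $|W|<Q^3$, it puts $W$ in one new heap and advances that heap to $\infty$. Otherwise it packs the clusters of $W$ into new heaps. Each has between $Q^3$ and $Q^3+K$ vertices, except that the last may be smaller. Let $t_0$ be the smallest label in $W$. In round $i=1,\dots,Q^3+1$, it advances every heap to $t_0+i\,\sigma(W)$.

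There are $O(|W|)$ calls to `Advance`. Hence `Cover`$(W)$ costs $O(|W|\log Q)$ plus the cost of scanning each vertex of $W$ at most once.

**Lemma 7.** Let a tight path from $x$ to $y$ lie in $W$. If $x$ is correct before `Cover`$(W)$, then that call scans $y$ while $y$ is correct.

*Proof.* With one heap this is Lemma 6. Otherwise $\sigma=\sigma(W)$ is positive by (D2), and every vertex $z$ of the path satisfies $t_0\le d(z)\le t_0+Q^3\sigma$. Say that $z$ is *due* in the first round $i$ with $d(z)<t_0+i\sigma$.

Split the path into maximal runs inside one cluster. We claim that the first vertex of each run is correct before the round in which it is due. This holds for $x$. If it holds for a run, then by Lemma 6 its last vertex is scanned, while correct, by the end of the round in which that vertex is due. The next arc weighs at least $\sigma$, so the next vertex is due in a later round. This proves the claim, and Lemma 6 for the last run completes the proof. ∎

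A *sweep* covers all windows in topological order, and then again in reverse order. By (D3) and Lemma 7, a sweep carries correctness from the first vertex of any tight path of local arcs to its last vertex, and then scans that vertex.

**The algorithm.** We perform a sweep, run the event loop below, and perform a second sweep.

The loop keeps a clock $t$, initially $0$, and a queue of events. While some key is finite, it pops an event of minimum key, sets $t\gets\max\{t,\text{key}\}$, and executes the event. Initially the queue holds `Open`$(S)$ for every station and `Wake`$(B)$ for every cell. Whenever a label drops, we decrease all keys that depend on it.

The vertices of woken cells are kept in *pools*. A pool $X$ is a Fibonacci heap with a period $\pi$, an *expiry* and a *horizon* $h$. Each period has at most one *unsealed* pool. To *run* $X$ is to set $h\gets t+\pi$, call `Advance`$(X,h)$, and push the event `Step`$(X)$.

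- **`Open`$(S)$.** Its key is the least label in the quiet windows of $S$, or $\infty$ if there are none. We *open* all unopened stations among $S$ and its ancestors, from the top down. To open $S'$, we cover its windows in topological order and push `Close`$(S')$ with key $t+\eta(S')/2$.

- **`Close`$(S)$.** We cover the windows of $S$ in reverse topological order.

- **`Wake`$(B)$.** Its key is the least label in $B$. Let $X$ be the unsealed pool for the period $\pi$ of $B$, created now if there is none. We delete any pending `Step`$(X)$, push the vertices of $B$ onto $X$, set the expiry of $X$ to $t+5Q\pi$, and run $X$. If $X$ has now received at least $Q^2$ vertices in total, we seal it.

- **`Step`$(X)$.** Its key is the maximum of $h$ and the least label in $X$, or $\infty$ if $X$ is empty. If $t$ exceeds the expiry of $X$, we discard $X$. Otherwise we run $X$.

### 3.2 Correctness

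For $\tau\ge0$, *time $\tau$* is the moment just after the last event executed with clock at most $\tau$. If there is no such event, it is the start of the loop. At time $\tau$ every pending key exceeds $\tau$. A `Close` event is executed with the clock equal to its key, since the clock cannot pass a pending key.

Call a tight arc $(u,v)$ *punctual* if $v$ is correct at time $d(u)+w(u,v)/2$.

**Lemma 8.** Let $z_0,\dots,z_{r+1}$ be a tight path. Suppose that $z_1,\dots,z_r$ lie in a cluster $C$ of a cell $B$, and that $z_0\notin C$. If $(z_0,z_1)$ is punctual, then so is $(z_r,z_{r+1})$.

*Proof.* Let $\pi$ be the period of $B$. Since $w(z_0,z_1)\ge\beta(C)\ge2\pi$, the vertex $z_1$ is correct at time $d(z_1)-\pi$. Hence `Wake`$(B)$ has been executed by time $d(z_r)$. Let $X$ be the pool that received $B$. A call `Advance`$(X,\tau)$ with $\tau>d(z_1)$ occurs at clock $\tau-\pi>d(z_1)-\pi$, so Lemma 6 applies.

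The clock at `Wake`$(B)$ was at least $d(u)$ for some $u\in B$, and $d(u)\ge d(z_r)-5Q\pi$. So from then on the expiry of $X$ is at least $d(z_r)$, and $X$ has not been discarded at time $d(z_r)$.

Suppose $z_r$ is still in $X$ at that time. The first unpopped $z_i$ is correct, so the least label in $X$ is at most $d(z_r)$. The key of `Step`$(X)$ exceeds $d(z_r)$, and therefore $h>d(z_r)$. But then the last call to `Advance` has popped $z_r$, by Lemma 6, a contradiction. So by time $d(z_r)$ the vertex $z_r$ was scanned while correct. ∎

**Lemma 9.** Let a tight path consist of a transit arc $f$, zero or more local arcs, and a transit arc $f'$. If $f$ is punctual, then so is $f'$.

*Proof.* Apply (D3) to the local part. Let $x_i$ be the first vertex of $P_i$, let $e_i$ be the arc entering it, and put $e_{q+1}=f'$. By (D4a) and (D4b), each $W_i$ has a station $S_i$. With $\eta_i=\eta(S_i)$, we have $\eta_1\le w(f)$ and $\eta_q\le w(f')$.

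Let $i$ be the largest index for which $e_i$ is punctual. It exists because $e_1=f$. Suppose that $i\le q$. If $W_i$ is timed, we apply Lemma 8 to each maximal run of $P_i$ inside a cluster. This makes $e_{i+1}$ punctual, a contradiction.

So $W_i$ is quiet. Put $x=x_i$. Since $x$ is correct at time $d(x)$, the station $S_i$ and all its ancestors have been opened by then. Let $S$ be one of these stations. It was opened by an event whose key was the label of a vertex $u$ in a quiet window of $S$ or of a descendant. By (D4c), $d(u)\ge d(x)-\eta(S)/8$. So $S$ was opened at a clock value
$$t(S)\in[\,d(x)-\eta(S)/8,\ d(x)\,].\tag{1}$$

*Case $i\le p$.* Each of $S_1,\dots,S_{i-1}$ equals the next station or is an ancestor of it. By (1), $t(S_1)>d(x_1)-w(f)/2$. As $f$ is punctual, $x_1$ is correct before $S_1$ is opened. Ancestors are opened first, and each station covers its windows in topological order. So $W_1,\dots,W_i$ are then covered in this order, by time $d(x)$. By Lemma 7, $e_{i+1}$ is punctual, a contradiction.

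*Case $i>p$.* Each of $S_i,\dots,S_{q-1}$ equals the next station or is a descendant of it. By (1), for $j\ge i$ the station $S_j$ is closed at a clock value in
$$[\,d(x)+3\eta_j/8,\ d(x)+\eta_j/2\,].$$
This is after $x$ becomes correct. If $S_{j+1}\ne S_j$, then $3\eta_{j+1}/8>\eta_j/2$, so $S_{j+1}$ is closed later than $S_j$. Closing uses reverse topological order, so $W_i,\dots,W_q$ are covered in this order. By Lemma 7, the last vertex $y$ of $P_q$ is scanned while correct, at a clock value of at most $d(x)+\eta_q/2\le d(y)+w(f')/2$. So $e_{q+1}$ is punctual, a contradiction. ∎

Now take any tight path whose first vertex is initially correct. It uses no deleted arc. If it has no transit arc, the first sweep makes its last vertex correct. Otherwise the first sweep makes its first transit arc punctual, and Lemma 9 makes all the others punctual. The head of the last transit arc is then correct when the loop ends, and the second sweep handles the rest of the path.

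### 3.3 Running time

Each window is covered at most six times, and each vertex enters at most one pool. So each vertex is scanned $O(1)$ times. A label affects $O(1)$ keys: one in a pool, one in the current `Cover`, and those of at most four events. Pools hold $O(Q^2)$ vertices. Everything except pushing and removing events therefore costs $O(m+n\log Q)$.

A `Step` that runs its pool pops at least one vertex, so $O(n)$ events are pushed in total. We store them in the heap of Lemma 1, with $A=\lceil\log^2n\rceil$. Call an event *old* if it is removed at an age greater than $A$. The next lemma shows that the queue costs $O(n\log\log n)$ apart from its `DecreaseKey` operations.

**Lemma 10.** There are $O(n/\log n)$ old events.

*Proof.* There are $O(n/\log n)$ events of the types `Open`, `Close` and `Wake`. The same bound holds for the `Step` events that are deleted or that discard their pool.

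At most $n/Q^2$ pools are sealed. After a pool is sealed, its runs are at least $\pi$ apart, and they stop within $5Q\pi$. These runs account for $O(n/Q)=O(n/\log n)$ events.

It remains to count the old `Step` events that run an unsealed pool. The *interval* of such an event extends from the clock value at its push to the clock value at its pop. For period $\pi$, it has length at least $\pi$, and it lies within $5Q\pi$ after the most recent `Wake` of that period. Intervals of one period have disjoint interiors.

Put a *mark* at the clock value of every $A$-th push. There are $O(n/A)$ marks, and the interval of each old event contains one. Group the old events by their most recent `Wake`. In a group of $k$ events, choose a mark in the first, third, fifth, … interval. Call the stretch between two successive chosen marks a *span*. A group yields at least $(k-2)/2$ spans. Each span has length between $\pi$ and $5Q\pi$, and the spans of one period have disjoint interiors.

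A span is a union of gaps between consecutive marks. Let it charge $\min\{1,g/\pi\}$ to each of its gaps, where $g$ is the length of the gap. Each span charges at least $1$ in total. A gap of length $g>0$ is charged at most once per period, and only by periods $\pi\ge g/(5Q)$. Distinct periods differ by a factor of at least two, so the gap receives at most $\log(5Q)+3$.

There are thus $O(n\log Q/A)=O(n/\log n)$ spans. There are also $O(n/\log n)$ groups, and the bound follows. ∎

This proves Proposition 4, given Theorem 5.

## 4 A fast decomposition

We now prove Theorem 5. In this section we treat arcs as undirected edges, except when we speak of distances and shortest paths. Let $N$ be the least power of two that is at least $16nQ^3$, and let $M=4Q^3N$. Then $\log M=O(\log n)$.

### 4.1 Clusters

Fix an order among edges of equal weight. Chazelle's algorithm [2] computes a minimum spanning tree $T$ on a pointer machine in $O(m\alpha(m,n))\subseteq O(m+n\log\log n)$ time.

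Root $T$ and traverse it bottom-up. Whenever the remaining subtree of a vertex has more than $K$ vertices, make that vertex an *anchor* and cut the subtree off. Make the root an anchor too. The set $R$ of anchors has size $O(n/K)$, and each component of $T-R$ has at most $K$ vertices.

Let $F$ be the minimum spanning tree of the graph in which all anchors are identified. An edge outside $T$ remains the heaviest edge of some cycle, so $F\subseteq T$. In the original graph, $F$ is a forest with one anchor per tree, and we root each tree at its anchor. Let $a(v)$ be the root of $v$. Let $\beta(v)$ be the largest weight on the path from $v$ to $a(v)$, and put $\beta(v)=0$ for anchors. This path has at most $K$ edges.

Call an edge of $F$ a *record* if it weighs at least $\beta$ of its parent end. The *clusters* are the components of $F$ after removing the records. Each anchor is a cluster by itself, and every cluster has at most $K$ vertices. Both $a$ and $\beta$ are constant on a cluster.

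Every edge of $F$ that leaves a cluster $C$ weighs at least $\beta(C)$. By the cycle property of $F$, so does every other edge that leaves $C$.

Contracting $F$ turns $T$ into a tree $T^*$ on $R$. Let $\lambda(a,a')$ be the largest weight on the path between $a$ and $a'$ in $T^*$, with $\lambda(a,a)=0$. This is an ultrametric. For an edge $f=uv$, write $\lambda(f)=\lambda(a(u),a(v))$. The cycle property of $T$ gives $\lambda(f)\le w(f)$.

An edge $xy$ of $T\setminus F$ weighs at least $\beta(x)$ and $\beta(y)$. Hence $a$ and $a'$ are connected by edges of weight at most $\lambda(a,a')$. Every edge $f$ can be crossed in either direction at cost at most $\kappa\,w(f)$, so
$$\operatorname{dist}(u,v)\le\kappa\big(K\beta(u)+K\beta(v)+n\,\lambda(a(u),a(v))\big).\tag{2}$$

Call $f$ *transit* if $w(f)<M\lambda(f)$, and *local* otherwise. The ends of a transit edge have different anchors, which completes (D1).

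We delete every local edge $f=uv$ with $w(f)>\frac Q2(\beta(u)+\beta(v))$. By (2), such an edge has $\operatorname{dist}(u,v)<w(f)/2+\kappa n\,w(f)/M<w(f)$, so it lies on no shortest path. The edges of $F$ are local and survive. No local edge between two anchors survives. Every surviving local edge satisfies
$$\lambda(f)\le w(f)/M\le Q\max\{\beta(u),\beta(v)\}/M.\tag{3}$$

**Cost.** We sort the edges of $T^*$ and build the tree of merges made by Kruskal's algorithm. Then $\lambda(f)$ is a lowest common ancestor query. The offline algorithm for these queries [1] uses union-find. By relabeling the smaller set at each union, it takes $O(m+|R|\log n)$ time. We multiply each weight of $T^*$ by $N$ and by $M$ in $O(\log n)$ additions. We multiply each $\beta(v)$ by the fixed powers of two that we need in $O(\log Q)$ additions. Each edge is then classified in constant time.

### 4.2 Windows

Each anchor forms a window of scale $0$, which is its *home*.

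For the other vertices, keep the local edges whose ends have $\beta$-values within a factor less than $Q^2$. Call the resulting components *groups*. If $b$ is the least $\beta$-value in the group of $v$, let $\sigma_v$ be the number of the form $bQ^i$ with $\sigma_v\le\beta(v)<Q\sigma_v$.

The *home* of $v$ is the window of scale $\sigma_v$ defined as follows: it is the component of $v$ in the graph of local edges on
$$\{u:\sigma_v\le\beta(u)<Q^2\sigma_v\}.$$
This component stays inside the group of $v$. A vertex $u$ therefore lies in at most two windows, of scales $\sigma_u$ and $\sigma_u/Q$. Windows are unions of clusters.

Put $W\to W'$ if $\sigma(W)>\sigma(W')$ and some local edge has one end in each window. This graph is acyclic and has $O(m)$ arcs.

Let $u$ and $v$ lie in a window of scale $\sigma>0$. By (3) and the ultrametric inequality, $\lambda(a(u),a(v))\le Q^3\sigma/M$. Then (2) gives
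$$\operatorname{dist}(u,v)\le2\kappa KQ^2\sigma+\kappa nQ^3\sigma/M\le Q^3\sigma.$$
This proves (D2).

**Cost.** We search each group from a vertex of least $\beta$, keeping the numbers $bQ^i$ in a list that grows on demand. The exponent changes by at most two along an edge. So the list is linear in the size of the group, and each entry takes $O(\log Q)$ additions. One search per window then finds all windows in $O(m)$ time.

**Lemma 11.** If $x,y,z$ appear in this order on a shortest path of local arcs, then $\beta(y)\le Q\max\{\beta(x),\beta(z)\}$.

*Proof.* Let $L$ be the length of the path from $x$ to $z$. Its arcs are local, so $\lambda(a(x),a(z))\le L/M$. By (2), $L\le\kappa K(\beta(x)+\beta(z))+L/2$. Hence $L\le Q\max\{\beta(x),\beta(z)\}$. Either $y$ is in the cluster of $x$, or the path enters the cluster of $y$ and $\beta(y)\le L$. ∎

**Proof of (D3).** Starting at the first vertex $x$ of the path, take the longest subpath inside the home $W$ of $x$. If a next vertex $y$ exists, it lies in another cluster, and there are two possibilities.

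- The exit is *downward*: $\beta(y)<\sigma(W)$. Then $W$ has an arc to the home of $y$, and we repeat from $y$.
- The exit is *upward*: $\beta(y)\ge Q^2\sigma(W)$ and $\beta(y)>Q\beta(x)$. This includes the case that $x$ is an anchor. We stop.

This yields $P_1,\dots,P_p$ with $W_1\to\dots\to W_p$. If the path is exhausted, we are done.

Otherwise let $x$ be the first vertex of $P_p$, and let $y$ be the vertex after $P_p$. Let $z$ be $y$ or any later vertex. Lemma 11 gives
$$\beta(z)\ge\beta(y)/Q>\beta(x).$$
So $z$ is not an anchor, and its home has scale greater than $\beta(z)/Q\ge\sigma(W_p)$.

We now apply the same procedure to the rest of the path, starting from its far end. Suppose a subpath that starts at $z$ had an upward exit to $y'$. Then $\beta(y')>Q\beta(z)=Q\max\{\beta(x),\beta(z)\}$, although $y'$ lies between $x$ and $z$. This contradicts Lemma 11. So all exits are downward, and we obtain $W_q\to\dots\to W_{p+1}$. Finally, $W_{p+1}\to W_p$, because $W_{p+1}$ contains $y$ and has the larger scale. ∎

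### 4.3 Stations

To *thin* a sorted list of positive numbers, keep the first number, and then keep each number that is at least twice the last one kept. Every number $x$ in the list gets a kept representative $y$ with $y\le x<2y$.

Let $\Theta$ be the result of thinning all numbers $2^i\lambda$, where $\lambda$ is a weight of $T^*$ and $0\le i<\log M$. Their halves are available too. Sorting these numbers takes $O(|R|\log^2n)\subseteq O(n)$ time.

Suppose a vertex $v$ has a transit edge, and let $f$ be its lightest one. Then $\lambda(f)\le w(f)<M\lambda(f)$. We search for $w(f)$ in a balanced tree on the $\log M$ multiples of $\lambda(f)$, in $O(\log\log n)$ time. This gives $\eta(v)\in\Theta$ with
$$\eta(v)\le w(f)<4\eta(v).$$
For all other vertices put $\eta(v)=\infty$.

Let $\eta(W)$ be the least $\eta(v)$ over the vertices of all windows from which $W$ is reachable, including $W$ itself. One pass in topological order computes these values. We assign exactly the windows with finite $\eta(W)$. Suppose the minimum is attained at $v\in W^*$, with lightest transit edge $f$. Then
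$$\sigma(W)\le\sigma(W^*)\le\beta(v)\le w(f)<4\eta(W).\tag{4}$$

An *$\eta$-region* is a class of anchors under the relation $N\lambda(a,a')\le\eta$. By (3) and the choice of $M$, a local edge whose ends have $\beta<4Q^2\eta$ has both its anchors in one $\eta$-region. This gives the following fact.

> $(*)$ If $\sigma(W)<4\eta$, then $a(u)$ lies in the same $\eta$-region for all vertices $u$ of $W$ and of the windows reachable from $W$.

By (4) and $(*)$, the anchors of an assigned window $W$ lie in one $\eta(W)$-region $Y$. Its station is the pair $(Y,\eta(W))$. The parent of a station $(Y,\eta)$ is the station $(Y',\eta')$ with $Y'\supseteq Y$ and the least $\eta'>\eta$, if one exists. Regions are nested, so every station with $Y'\supseteq Y$ and $\eta'>\eta$ is an ancestor.

Property (D4a) holds by definition. If $W\to W'$, then $\eta(W')\le\eta(W)$, and (D4b) follows from $(*)$.

Call an assigned window *quiet* if $8Q^3\sigma(W)\le\eta(W)$, and *timed* otherwise. A vertex $u$ in a quiet window of $(Y,\eta)$ or of a descendant has $a(u)\in Y$ and $\beta(u)\le\eta/(8Q)$. By (2), two such vertices are at distance at most $\eta/16+\kappa n\eta/N\le\eta/8$. This is (D4c).

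**Lemma 12.** There are $O(|R|\log n)$ stations.

*Proof.* Let $(Y,\eta)$ be the station of $W$, and take $W^*$, $v$ and $f=vu$ as in (4). Applying $(*)$ to $W^*$ shows that $a(v)\in Y$. Also $\eta/M<\lambda(f)<4\eta$.

Consider the path from $a(v)$ to $a(u)$ in $T^*$. If it stays in $Y$, take its heaviest edge. Otherwise take its first edge that leaves $Y$, which weighs more than $\eta/N$ and at most $\lambda(f)$. Either way we have an edge of $T^*$ with an end in $Y$ and with weight in $(\eta/M,4\eta)$.

A given edge qualifies for $O(\log M)$ values $\eta\in\Theta$. The value $\eta$ and an end of the edge determine the station. ∎

**Cost.** We go through $\Theta$ in increasing order and merge regions by relabeling the smaller one. At $\eta$, each window with $\eta(W)=\eta$ looks up its region in constant time. Each region keeps a list of its stations that have no parent yet. These lists are concatenated on merging, and a new station adopts the list of its region. This takes $O(n+|R|\log n)$ time.

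### 4.4 Cells

For each cluster $C$ that lies in a timed window, choose one such window, and let $(Y,\eta)$ be its station. By (4) and the definition of timed windows,
$$\eta/(8Q^3)<\beta(C)<4Q^2\eta.$$
So the *slot* $\lfloor\log(8Q^3\beta(C)/\eta)\rfloor$ takes one of $O(\log Q)$ values. We find it by doubling, while walking along a list of slots kept at the station.

Pack the clusters with the same station and slot into cells of between $K$ and $2K$ vertices, allowing one smaller cell. By Lemma 12, the number of cells is
$$O(n/K+|R|\log n\log Q)=O(n/\log n).$$

Let $b$ be the least $\beta$-value in a cell. All its $\beta$-values lie in $[b,2b)$. Its anchors lie in $Y$, and $n\eta/N<b$. By (2), distances within the cell are at most $\kappa(4Kb+b)\le5\kappa Kb$.

Finally, sort and thin the numbers $b/2$ of all cells, in $O(n)$ time. The period $\pi$ of a cell is the representative of its number. Then $2\pi\le b<4\pi$, so distances within the cell are at most $20\kappa K\pi=5Q\pi$. This is (D5).

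This completes the proof of Theorem 5, and with it Proposition 4.

## 5 An asymmetry-aware algorithm

It remains to remove the assumptions that the graph is strongly connected and that $\kappa$ is known.

*Proof of Theorem 2.* Give the source the label $0$ and every other vertex the label $\infty$. Compute the strongly connected components in linear time [9], and process them in topological order. After finishing a component, scan its vertices once more to pass their labels to later components. A shortest path between two vertices of a component stays inside it, so each component has asymmetry at most $\kappa$.

Consider a component with $n'$ vertices and $m'$ arcs. If $n'$ is at most a constant, use Dijkstra's algorithm. Otherwise make the guesses
$$\kappa_0=2^{\lceil m'/n'+\log\log n'\rceil},\qquad\kappa_{j+1}=\kappa_j^2.$$
If $\kappa_j\ge n'$, run Dijkstra's algorithm with a Fibonacci heap and stop. If not, run Proposition 4 with $\kappa_j$. Then test whether $D(v)\le D(u)+w(u,v)$ holds for every original arc of the component. Labels never fall below their correct values, so the test succeeds exactly when all of them are correct. In that case we stop.

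Guess $j$ costs $O(n'\log\kappa_j)$, whether or not it is large enough, and these costs double at each step. We stop at the latest when $\kappa_j\ge\min\{\kappa,n'\}$. The total is therefore
$$O(m'+n'\log\log n'+n'\log\min\{\kappa,n'\}).$$
Summing over the components gives the stated bound. The arcs that last lowered each label form a shortest path tree. ∎
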